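# A symplectic Kostant–Sekiguchi homeomorphism for every real semisimple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kostant showed that a minimal coadjoint orbit of a real simple Lie group is obtained by symplectic induction from a projective orbit of the maximal compact subgroup. We prove the corresponding statement for all nilpotent orbits at once, compatibly with their closures. More generally, we construct an equivariant homeomorphism between the elements with real spectrum in $\mathfrak p_{\mathbb C}$ and those in $\mathfrak g$. On every orbit it carries Kostant's explicit form $dd^c|z|$ to the Kirillov–Kostant–Souriau form. A homeomorphism, without the symplectic property, was previously known only in classical types, by work of Chen and Nadler. In particular, corresponding real and symmetric orbit closures are homeomorphic in every type, and a conjecture of Chen, Vilonen and Xue holds in every type. The main new tool is a Moser theorem for singular Kähler potentials on singular cones.

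## 1. Introduction

### Notation

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a noncompact real semisimple Lie algebra with Cartan involution $\theta$ and Killing form $B$. Let $G$ be an open subgroup of $\operatorname{Aut}\mathfrak g$, let $K$ be the centralizer of $\theta$ in $G$, and let $K_{\mathbb C}$ be the complexification of $K$. Let $G_{\mathbb C}$ be the connected adjoint group of $\mathfrak g_{\mathbb C}$.

A bar denotes conjugation with respect to $\mathfrak g$, and $|z|^2=-B(z,\theta\bar z)$. We write $\mathfrak g'$, $\mathfrak p_{\mathbb C}'$, $\mathfrak g_{\mathbb C}'$ for the sets of elements $x$ of $\mathfrak g$, $\mathfrak p_{\mathbb C}$, $\mathfrak g_{\mathbb C}$ such that $\operatorname{ad}x$ has real spectrum. The first two contain the nilpotent cones $\mathcal N_{\mathbb R}\subset\mathfrak g$ and $\mathcal N_\theta\subset\mathfrak p_{\mathbb C}$.

Identify $\mathfrak g$ with $\mathfrak g^*$ by $B$. Each $G$-orbit then has the symplectic form
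$$\omega_{KKS}([a,x],[b,x])=B(x,[a,b]).$$

On a complex manifold put $d^cf=-df\circ J$. On $\mathfrak p_{\mathbb C}\setminus0$ we have
$$dd^c|z|=d(r\alpha),\qquad r=2\pi|z|,\qquad \alpha=\tfrac1{2\pi}d^c\log|z|.$$
Here $\alpha$ is the connection form of the Hopf bundle, and its curvature is the Fubini–Study form. Thus $dd^c|z|$ is the form that Kostant's *symplectic induction* [Ko, §1.3] produces from $\mathbb P(\mathfrak p_{\mathbb C})$.

The Kostant–Sekiguchi correspondence [Se] is a bijection between the $G$-orbits in $\mathcal N_{\mathbb R}$ and the $K_{\mathbb C}$-orbits in $\mathcal N_\theta$. If $(h,e,f)$ is an $\mathfrak{sl}_2$-triple in $\mathfrak g$ with $\theta e=-f$, it pairs the orbit of $e$ with that of $\frac12(e+f-ih)$. (Kostant uses the opposite sign for $\omega_{KKS}$, and accordingly the conjugate element.)

### Previous results

* Kostant [Ko, Theorem 3.10] proved that a *minimal* nilpotent $G$-orbit is $K$-equivariantly symplectomorphic to its partner with the form $dd^c|z|$. The proof uses the transitivity of $K\times\mathbb R_+$, which fails for general orbits.
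* Vergne [V1], using Kronheimer's work [Kr], proved that corresponding nilpotent orbits are $K$-diffeomorphic. Biquard [Bi2] and Bielawski [Bie] extended this to other orbits. These results treat one orbit at a time. They identify $\omega_{KKS}$ with a Kähler form defined through Nahm's equations (see [Br]), which in general differs from Kostant's form.
* For complex groups, Vergne [V2] compared $\omega_{KKS}$ with the flat Kähler form, in connection with a conjecture of Vogan. She showed that the two Liouville measures have the same push-forward to $\mathfrak k^*$.
* For $\mathfrak g$ of *classical type*, Chen and Nadler [CN] used quiver varieties to construct an orbit-preserving $K$-equivariant homeomorphism $\mathfrak p_{\mathbb C}'\cong\mathfrak g'$. In those types this answered the open question of whether corresponding orbit closures have the same singularities. It also proved, in those types, a conjecture of Chen, Vilonen and Xue on nearby cycles.

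### New results

**Theorem A.** *For every $\mathfrak g$ there is a homeomorphism $\Phi:\mathfrak p_{\mathbb C}'\to\mathfrak g'$ with the following properties.*

1. *$\Phi$ commutes with $K$ and with positive scalars, and $\Phi(z)$ is $G_{\mathbb C}$-conjugate to $z$.*
2. *$\Phi$ maps each nonzero $K_{\mathbb C}$-orbit diffeomorphically onto a $G$-orbit, and on that orbit*
$$\Phi^*\omega_{KKS}=dd^c|z|.$$
3. *For $z\ne0$, the $\mathfrak k$-component of $\Phi(z)$ is $i[z,\bar z]/|z|$.*
4. *On nilpotent orbits $\Phi$ induces the Kostant–Sekiguchi correspondence. For $x\in\mathfrak p$ it maps $K_{\mathbb C}x$ onto $Gx$.*

To my knowledge, the existence of any such homeomorphism is new in the exceptional types. Properties 2 and 3 appear to be new even for a single general nilpotent orbit of $\mathfrak{sl}_n(\mathbb R)$.

**Corollary B.** *Let $O_{\mathbb R}$ and $O_\theta$ be corresponding nonzero nilpotent orbits.*

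1. *$O_{\mathbb R}$ is $K$-equivariantly symplectomorphic to the symplectic induction of $\mathbb P(O_\theta)$ with its Fubini–Study form.*
2. *The map $z\mapsto\Phi(|z|z)$ is a $K$-equivariant homeomorphism $\mathcal N_\theta\to\mathcal N_{\mathbb R}$. On each orbit it pulls $\omega_{KKS}$ back to the flat form $\frac12dd^c|z|^2$. It pulls the projection to $\mathfrak k$ back to $i[z,\bar z]$.*

So the symplectic quotients of $\overline{O_{\mathbb R}}$ by $K$ are those of the affine cone $\overline{O_\theta}$ in a Hermitian vector space. Also, the equality of measures in [V2] holds for all real groups and is induced by a map.

**Corollary C.** *The following hold in every type.*

1. *Corresponding orbit closures in $\mathfrak p_{\mathbb C}'$ and $\mathfrak g'$ are $K$-equivariantly homeomorphic as stratified spaces.*
2. *(The Chen–Vilonen–Xue conjecture.) Let $G$ be connected, let $P=MAN$ be a minimal parabolic subgroup, and let $\pi:G\times_P\mathfrak n\to\mathcal N_{\mathbb R}$ be the real Springer map. Then $\Phi$ carries Grinberg's nearby cycle sheaf [Gr] on $\mathcal N_\theta$, taken without shift, to $R\pi_*\mathbb C$.*

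**The restriction to real spectrum is necessary.** Suppose $x\in\mathfrak g$ has elliptic part $x_e\neq0$. After conjugation, $x_e\in\mathfrak k$. Then $[x_e,x]=0$ and $B(x_e,x)=B(x_e,x_e)\ne0$. But $[x_e,z]=0$ implies $B(x_e,i[z,\bar z])=0$. Hence no $K$-equivariant map $Gx\to\mathfrak p_{\mathbb C}$ is compatible with the moment maps.

### Method

In §3 we study solutions of Nahm's equations for all orbits together. Uniform estimates show that the known orbitwise diffeomorphisms form a homeomorphism $\Psi$. They also show that $\Psi^*\omega_{KKS}=dd^c\rho$ for a single continuous function $\rho$.

It remains to pass from $\rho$ to $|z|$. Moser's argument does not apply directly: $\rho$ is singular along orbit boundaries, the flow could reach a boundary in finite time, and the flows on different orbits need not fit together. Section 2 resolves these problems. We add terms to the potentials that prevent the flow from reaching any boundary, and then show that these terms do not change the symplectic structure.

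The added terms adapt Grauert's complete Kähler metrics [Gra]. Continuity of the flow is proved by the energy method for limits of gradient flows, as in [SS].

## 2. A Moser theorem for singular cones

In this section $K$ is any compact Lie group acting unitarily on a Hermitian vector space $V\neq0$. Put $H=K_{\mathbb C}$ and $\mathfrak h=\operatorname{Lie}H$. We assume that:

* no nonzero vector is killed by $\mathfrak h$;
* each fibre of the quotient map $\chi:V\to V/\!/H$ contains finitely many orbits.

Let $X\subset V$ be a closed set stable under $H\times\mathbb R_+$. "Orbit" means $H$-orbit, and "homogeneous" means of degree one under $\mathbb R_+$.

For a function $\phi$ that is smooth on an orbit, or on an open subset of $V$, put
$$\omega_\phi=dd^c\phi,\qquad g_\phi(v)=\omega_\phi(v,iv),\qquad m_\phi^a(z)=d\phi(iaz)\quad(a\in\mathfrak k).$$
Thus $g_\phi(v)$ is the Laplacian of $\phi$ along a holomorphic disc with velocity $v$. If $\phi$ is $K$-invariant, Cartan's formula gives $\iota_{az}\omega_\phi=dm^a_\phi$.

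Write $\|v\|_z^2=|v|^2/|z|$. A direct computation gives
$$\|v\|_z^2\le g_{|z|}(v)\le2\|v\|_z^2. \tag{1}$$

**Definition.** Let $X^\circ\subset X\setminus0$ be open and stable under $H\times\mathbb R_+$. A *potential* on $X^\circ$ is a continuous, $K$-invariant, homogeneous function $\phi$, smooth on each orbit and with $\phi/|z|$ bounded, that satisfies two conditions.

* **(U)** For each $a\in\mathfrak h$, the functions $d\phi(az)$ and $g_\phi(az)$ are continuous on $X^\circ$.
* **(L)** There are a constant $c>0$ and real quadratic forms $q_{1,z}\le q_{2,z}\le\cdots$ on $V$, each continuous in $z\in X^\circ$, such that $q_{1,z}\ge c\|\cdot\|_z^2$ on $V$ and $q_{m,z}(v)\to g_\phi(v)$ for $v\in\mathfrak hz$.

For example, $|z|$ is a potential by (1).

We say that a homeomorphism $F$ *carries $\phi_0$ to $\phi_1$* if it commutes with $K\times\mathbb R_+$, restricts to a diffeomorphism of each orbit, and satisfies
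$$F^*\omega_{\phi_1}=\omega_{\phi_0},\qquad m^a_{\phi_1}\circ F=m^a_{\phi_0}$$
on each nonzero orbit.

**Theorem 2.1.** *For any two potentials on $X\setminus0$, some homeomorphism of $X$ carries the first to the second.*

Let $n$ be the largest complex dimension of an orbit in $V$. Let $Z_k$ be the union of the orbits of dimension at most $k$, so that $Z_0=\{0\}$ and $Z_n=V$. For $k<n$, the set $Z_k$ is the zero set of the $H$-equivariant polynomial map
$$P_k(z)=\Lambda^{k+1}(a\mapsto az)\in\operatorname{Hom}(\Lambda^{k+1}\mathfrak h,\Lambda^{k+1}V).$$
Using a $K$-invariant Hermitian norm on the target, put
$$\psi_k=\tfrac1{k+1}\log|P_k(z)|-\log|z|.$$
This is a continuous $K\times\mathbb R_+$-invariant map $V\setminus0\to[-\infty,\infty)$. It equals $-\infty$ exactly on $Z_k$. Off $Z_k$ it has two further properties.

* **(P1)** For $0\le s\le1$, the function $\log|z|+s\psi_k$ is plurisubharmonic. Hence so is $|z|e^{s\psi_k}$.
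* **(P2)** For fixed $a\in\mathfrak h$, the first and second derivatives of $\log|e^{\zeta a}z|$ and $\psi_k(e^{\zeta a}z)$ at $\zeta=0\in\mathbb C$ are bounded independently of $z$. This follows from $P_k(e^{\zeta a}z)=e^{\zeta a}P_k(z)$.

### 2.1. The Moser flow

Fix $k<n$, and let $\phi_0,\phi_1$ be potentials on $X^\circ=X\setminus Z_k$ with a common constant $c$. Put $f=\phi_1-\phi_0$ and $\phi_t=\phi_0+tf$. Let $\omega_t$, $g_t$, $\nabla_t$ be the corresponding Kähler form, metric and gradient on each orbit.

A *trajectory* is a curve in one orbit, defined on a subinterval of $[0,1]$, that solves $\dot x=-\nabla_tf$. Along a trajectory,
$$f(x(s))-f(x(s'))=\int_s^{s'}g_t(\dot x)\,dt. \tag{2}$$

**Lemma 2.2.** *There is a constant $C$ such that, for any two points $x,x'$ of any trajectory,*
$$|x'|\le C|x|,\qquad |x'-x|^2\le C\,|x|\,|f(x)-f(x')|.$$
*Moreover $\int (g_t(\dot x)/|x|)^{1/2}\,dt\le C$ along every trajectory.*

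*Proof.* Choose $M>0$ with $|f|\le M|z|$, and put $r=|x|^{1/2}$. Then $g_t(\dot x)\ge c|\dot x|^2/|x|\ge4c\,\dot r^2$. By (2) and Cauchy–Schwarz,
$$|r(s')-r(s)|^2\le\frac{M|s'-s|}{4c}\big(r(s)^2+r(s')^2\big).$$
If $|s'-s|\le c/M$, this gives $1/3\le r(s')/r(s)\le3$. Subdividing the interval proves the first inequality. The other two follow from it by (2) and Cauchy–Schwarz. ∎

For $k\le j<n$, call $Z_j$ *shielded* if for every $b\in\mathbb R$ there is $b'\in\mathbb R$ such that every trajectory meeting $\{\psi_j\ge b\}$ is contained in $\{\psi_j\ge b'\}$.

**Lemma 2.3.** *Suppose $Z_k,\dots,Z_{n-1}$ are shielded. Then all trajectories extend to $[0,1]$, and the time-one map is a homeomorphism of $X^\circ$ carrying $\phi_0$ to $\phi_1$.*

*Proof.* If an orbit $O\subset X^\circ$ has dimension $j$, then $\overline O\setminus O\subset Z_{j-1}$. By shielding and Lemma 2.2, each trajectory in $O$ stays in a compact subset of $O$. So trajectories extend in both time directions, and the time-one map $F$ is a diffeomorphism of $O$.

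The field $v_t=-\nabla_tf$ is $K\times\mathbb R_+$-invariant and satisfies $\iota_{v_t}\omega_t=-d^cf$. Hence $F$ is equivariant, and Moser's argument gives $F^*\omega_1=\omega_0$. The moment maps correspond because
$$\tfrac d{dt}\,m^a_{\phi_t}(x(t))=df(iax)+\omega_t(ax,v_t)=0.$$

It remains to prove continuity across orbits. Let $x_N$ be trajectories with $x_N(0)\to y_0\in X^\circ$, and let $j$ be the dimension of $Hy_0$. By shielding and Lemma 2.2, the $x_N$ lie in one compact subset of $X^\circ$. By (2) and (L), the derivatives $\dot x_N$ are bounded in $L^2([0,1],V)$. Pass to a subsequence such that $x_N\to y$ uniformly and $\dot x_N\to\dot y$ weakly.

*The curve $y$ lies in $Hy_0$.* It avoids $Z_{j-1}$ because $Z_{j-1}$ is shielded. If some $y(t)$ were outside $Z_j$, shielding of $Z_j$ would bound $\psi_j(x_N(0))$ from below for large $N$, contradicting $y_0\in Z_j$. So $y$ lies in
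$$\chi^{-1}(\chi(y_0))\cap(Z_j\setminus Z_{j-1}).$$
This set is a finite union of relatively closed orbits. The claim follows by connectedness.

*The curve $y$ is a trajectory.* By (2),
$$f(x_N(0))-f(x_N(1))=\frac12\int_0^1\big(g_t(\dot x_N)+g_t(\nabla_tf)(x_N)\big)\,dt. \tag{3}$$
Let $q_m^t$ be the linear interpolation between the forms in (L) for $\phi_0$ and for $\phi_1$. By weak lower semicontinuity,
$$\liminf_N\int g_t(\dot x_N)\,dt\ \ge\ \int q^t_{m,y(t)}(\dot y)\,dt.$$
As $m\to\infty$, the right side increases to $\int g_t(\dot y)\,dt$, since $\dot y$ is tangent to $Hy_0$ almost everywhere. Next,
$$g_t(\nabla_tf)(z)=\sup_{a\in\mathfrak h}\big(2\,df(az)-g_t(az)\big)$$
is lower semicontinuous in $z$ by (U). Fatou's lemma and (3) now give
$$-\int_0^1df(\dot y)\,dt=f(y(0))-f(y(1))\ge\frac12\int_0^1\big(g_t(\dot y)+g_t(\nabla_tf)(y)\big)\,dt.$$
This says that $\int g_t(\dot y+\nabla_tf)\,dt\le0$. So $y$ is the unique trajectory starting at $y_0$.

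All subsequential limits therefore coincide, and $F(x_N(0))\to F(y_0)$. Reversing time shows that $F^{-1}$ is continuous. ∎

### 2.2. Shielding terms

For $1\le j<n$ define
$$\sigma_j(z)=|z|\,\kappa(\psi_j(z)),\qquad \kappa(\psi)=\sum_{l\ge1}l^{-2}\exp(2^{-l}\psi).$$
This function is continuous, $K$-invariant and homogeneous, and it vanishes on $Z_j$. Off $Z_j$ it is smooth, and it is plurisubharmonic by (P1).

**Lemma 2.4.**

1. *If $\phi$ is a potential, then so is $\phi+\sigma_j$, with the same constant $c$.*
2. *In the setting of §2.1, if $g_t\ge g_{\sigma_j}$ on all orbits and for all $t$, then $Z_j$ is shielded.*

*Proof.* (1) The functions $\kappa,\kappa',\kappa''$ tend to $0$ at $-\infty$. By (P2), $d\sigma_j(az)$ and $g_{\sigma_j}(az)$ tend to $0$ as $z$ approaches $Z_j$. They vanish on $Z_j$, so (U) holds.

For (L), choose continuous cutoffs $\vartheta_m\ge0$ on $V\setminus0$ that vanish near $Z_j$ and increase to $1$ off $Z_j$. Then use the forms $q_m+\vartheta_m\,g_{\sigma_j}$.

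(2) For a smooth plurisubharmonic function $u$ we have $g_{e^u}(v)\ge e^u\,du(v)^2$. Take $u=\log|z|+2^{-l}\psi_j$. On the layer $-2^{l+1}\le\psi_j\le-2^l$ we get
$$g_t(v)\ge l^{-2}e^{-2}|z|\,du(v)^2.$$
Therefore, on that layer,
$$2^{-l}|d\psi_j(v)|\le|du(v)|+|v|/|z|\le(el+c^{-1/2})\,\big(g_t(v)/|z|\big)^{1/2}.$$
Crossing the $l$-th layer thus contributes at least $(el+c^{-1/2})^{-1}$ to the integral in Lemma 2.2. That integral is uniformly bounded, while the sum of these contributions over $l$ diverges. So a trajectory that meets $\{\psi_j\ge b\}$ crosses a number of layers below $b$ that is bounded in terms of $b$ alone. ∎

To compare $\phi$ with $\phi+\sigma_k$, we use an intermediate function that equals each of them on infinitely many shells around $Z_k$.

**Lemma 2.5.** *Fix $1\le k<n$ and $\eta>0$, and write $\psi=\psi_k$, $\sigma=\sigma_k$. There are a smooth, $K$-invariant, homogeneous function $\nu$ on $V\setminus Z_k$ and numbers $b_l\to-\infty$ such that:*

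1. *$g_\nu\ge-\eta\|\cdot\|^2$;*
2. *$\nu/|z|$ is bounded and tends to $0$ uniformly as $\psi\to-\infty$;*
3. *on the shell $\{b_l<\psi<b_l+1\}$, we have $\nu=0$ for odd $l$ and $\nu=\sigma$ for even $l$.*

*Proof.* Let $(\nu',\nu'')$ be $(0,\sigma)$ or $(\sigma,0)$, and let $b\le0$. For each sufficiently small $\epsilon>0$ we construct a *switch*. This is a smooth, $K$-invariant, homogeneous function $\tilde\nu$ on $V\setminus Z_k$ such that:

* $\tilde\nu=\nu'$ where $\psi\ge b$, and $\tilde\nu=\nu''$ where $\psi$ is sufficiently negative;
* $g_{\tilde\nu}\ge-\eta\|\cdot\|^2$ and $|\tilde\nu|\le\sigma+2\epsilon|z|$.

Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[b,\infty)$ and to $1$ on $(-\infty,b-1]$. For $0<s\le1$ put
$$w=\epsilon\,\vartheta(\psi)\,|z|\,(2e^{s\psi}-1).$$
Where $\psi\le b-1$, (P1) and (1) give $g_w\ge-2\epsilon\|\cdot\|^2$. The region $b-1\le\psi\le b$ is compact modulo $\mathbb R_+$. So there $g_w\ge-C_b\,\epsilon\|\cdot\|^2$, with $C_b$ independent of $s$.

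Make the following choices in order.

* Take any $\epsilon$ with $(C_b+4)\epsilon\le\eta$.
* Choose $b'<b-2$ such that $\sigma\le\epsilon|z|/4$ where $\psi\le b'+1$.
* Choose $s>0$ so small that $w\ge\epsilon|z|/2$ where $|\psi-b'|\le1$.

Note that $w\le-\epsilon|z|/2$ where $\psi$ is sufficiently negative.

Let $\beta$ be a smooth even probability density supported in $[-1,1]$. Put $\tilde\nu=\nu'+w$ where $\psi\ge b'$. Where $\psi\le b'$, put
$$\tilde\nu=\int\max\big(\nu'+w+\tfrac{\epsilon t}4|z|,\ \nu''\big)\,\beta(t)\,dt.$$
The integral is smooth, because $u\mapsto\int\max(u+t,0)\beta(t)\,dt$ is smooth. It equals $\nu'+w$ where $|\psi-b'|\le1$, and it equals $\nu''$ where $\psi$ is sufficiently negative. After adding $2\epsilon|z|$, it is an average of maxima of plurisubharmonic functions. Hence $g_{\tilde\nu}\ge-4\epsilon\|\cdot\|^2$ where $\psi\le b'$. So $\tilde\nu$ is a switch.

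Now put $b_1=0$, and $\nu=0$ where $\psi\ge0$. Given $b_l$, take a switch with $b=b_l$ and $\epsilon\le1/l$, going from $0$ to $\sigma$ if $l$ is odd and from $\sigma$ to $0$ if $l$ is even. Choose $b_{l+1}\le b_l-1$ such that the switch equals $\nu''$ where $\psi<b_{l+1}+1$. Let $\nu$ equal this switch where $b_{l+1}\le\psi\le b_l$. The resulting function has the three properties. ∎

### 2.3. Proof of Theorem 2.1

Let $\phi$ be a potential on $X\setminus0$ with constant $c$. Put $\Sigma_k=\sum_{k\le j<n}\sigma_j$, so that $\Sigma_n=0$. We claim that for $1\le k<n$, some homeomorphism of $X$ carries $\phi+\Sigma_{k+1}$ to $\phi+\Sigma_k$.

Take $\nu$ from Lemma 2.5 with $\eta=c/2$. Then $\phi+\nu$ is a potential on $X\setminus Z_k$, with the forms $q_m+g_\nu$ in (L). By Lemma 2.4(1), so are
$$\phi+\Sigma_{k+1},\qquad\phi+\nu+\Sigma_{k+1},\qquad\phi+\sigma_k+\Sigma_{k+1}.$$
Consider the flow from the first to the second, or from the second to the third. The difference $f$ is $\nu$ or $\sigma_k-\nu$.

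For $j>k$, the set $Z_j$ is shielded by Lemma 2.4(2). The function $f$ vanishes identically on shells with $b_l$ arbitrarily negative. A trajectory that meets such a shell is constant, so no trajectory crosses one. Thus $Z_k$ is shielded too. Lemma 2.3 gives a homeomorphism $F$ of $X\setminus Z_k$.

Extend $F$ by the identity on $X\cap Z_k$. Continuity at $0$ follows from Lemma 2.2. Suppose that $z\in X\setminus Z_k$ tends to a nonzero point of $Z_k$. Then $\psi_k(z)\to-\infty$, and by shielding $\psi_k(F(z))\to-\infty$. Hence $f(z)-f(F(z))\to0$, and Lemma 2.2 gives $|F(z)-z|\to0$. The same argument applies to $F^{-1}$. So the extension is a homeomorphism of $X$.

Since $\sigma_k=0$ on $Z_k$, the composite of the two extended maps proves the claim. Composing over $k$, we can carry $\phi$ to $\phi+\Sigma_1$.

Finally, let $\phi_0,\phi_1$ be two potentials, and consider the flow from $\phi_0+\Sigma_1$ to $\phi_1+\Sigma_1$ on $X\setminus0$. The sets $Z_j$ with $j\ge1$ are shielded by Lemma 2.4(2). The set $Z_0$ is shielded because $\psi_0$ is bounded. Apply Lemma 2.3, and extend to $0$ by Lemma 2.2. We have now carried $\phi_0$ to $\phi_0+\Sigma_1$, then to $\phi_1+\Sigma_1$, and then to $\phi_1$. ∎

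## 3. Nahm's equations for all orbits at once

Let $\mathfrak u=\mathfrak k\oplus i\mathfrak p$, with inner product $\langle\,,\rangle=-B$ and adjoint group $U$. Through $\operatorname{ad}$ we regard elements of $\mathfrak g_{\mathbb C}$ as $d\times d$ matrices. Then $\mathfrak u$ consists of skew-Hermitian matrices, and $|\cdot|$ is the Hilbert–Schmidt norm.

Let $W$ be the set of solutions $T:[0,\infty)\to\mathfrak u^3$ of
$$\dot T_1=[T_2,T_3],\qquad\dot T_2=[T_3,T_1],\qquad\dot T_3=[T_1,T_2]$$
such that $T_1(t)\to0$ and $T_3(t)\to0$ as $t\to\infty$. We topologize $W$ as a subset of $\mathfrak u^3$, through $T\mapsto T(0)$. Automorphisms of $\mathfrak u$ act on $W$, and $\lambda>0$ acts by $T(t)\mapsto\lambda T(\lambda t)$. Put
$$\mathbf z(T)=i\big(T_2(0)+iT_3(0)\big),\qquad\mathbf x(T)=T_1(0)+iT_2(0).$$

We use the following result about individual orbits.

**Theorem 3.1** (Kronheimer [Kr], Biquard [Bi1], Kovalev [Kv]; see [Bie, §2.2]). *Let $\tau\in\mathfrak u$. Let $s_1,s_2,s_3\in\mathfrak u$ commute with $\tau$ and satisfy $[s_1,s_2]=-s_3$ cyclically. The solutions asymptotic to a $U$-conjugate of $(0,\tau,0)+(s_1,s_2,s_3)/(1+t)$ form a manifold $\mathcal M\subset W$. It has a $U$-invariant hyperkähler structure $(g,I_1,I_2,I_3=I_1I_2)$, with Kähler forms $\omega_j=g(I_j\cdot,\cdot)$, such that:*

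1. *$\iota_{a^\#}\omega_j=dB(T_j(0),a)$, where $a^\#$ is the vector field generated by $a\in\mathfrak u$;*
2. *$\mathbf z$ is an $I_1$-biholomorphism onto the $G_{\mathbb C}$-orbit of $i\tau+i(s_2+is_3)$;*
3. *$\mathbf x$ is an $I_3$-biholomorphism onto the $G_{\mathbb C}$-orbit of $i\tau+s_1+is_2$.*

This is the case $(\tau_1,\tau_2,\tau_3)=(0,\tau,0)$ of the cited theorem, in the gauge $T_0=0$. Its genericity hypothesis holds for both $I_1$ and $I_3$, since the pairs $(\tau_2,\tau_3)$ and $(\tau_1,\tau_2)$ have the same centralizer as the whole triple.

The orbits in (2) and (3) coincide. Indeed, unless all $s_j$ vanish, the two nilpotent parts are nonzero nilpotent elements of one copy of $\mathfrak{sl}_2(\mathbb C)$ that commutes with $\tau$. By the Jordan decomposition and the Jacobson–Morozov theorem, every orbit in $\mathfrak g_{\mathbb C}'$ occurs.

### 3.1. The homeomorphism

Put $\alpha=iT_1$ and $\beta=T_2+iT_3$. Nahm's equations become
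$$\dot\beta=[\alpha,\beta],\qquad\dot\alpha=\tfrac12[\beta,\beta^*].$$
The next lemma is a form of Donaldson's convexity argument [Do].

**Lemma 3.2.** *Let $T,T'\in W$ and $p_0\in G_{\mathbb C}$ satisfy $\mathbf z(T')=p_0\,\mathbf z(T)\,p_0^{-1}$. Let $p(t)\in G_{\mathbb C}$ solve $\dot p=\alpha'p-p\alpha$ with $p(0)=p_0$. Then $\beta'=p\beta p^{-1}$, and $|p-(p^*)^{-1}|$ is nonincreasing. Moreover, $\mathbf z$ is injective on $W$.*

*Proof.* The functions $\beta'$ and $p\beta p^{-1}$ solve the same linear equation with the same initial value, so they are equal.

Define operators on matrices by $\mathcal Aq=\alpha'q-q\alpha$ and $\mathcal Bq=\beta'q-q\beta$. Then $\mathcal A$ is self-adjoint, $\dot{\mathcal A}=\frac12[\mathcal B,\mathcal B^*]$, $\dot p=\mathcal Ap$, and $\mathcal Bp=0$. For $y=|p|^2$ it follows that
$$\dot y=2(\mathcal Ap,p),\qquad\ddot y=4|\mathcal Ap|^2+|\mathcal B^*p|^2\ge\dot y^2/y.$$
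So $\log y$ is convex. Its derivative tends to $0$ because $\mathcal A\to0$. Hence $|p|$ is nonincreasing. Exchanging $T$ and $T'$ shows that $|p^{-1}|$ is nonincreasing. Therefore
$$|p-(p^*)^{-1}|^2=|p|^2+|p^{-1}|^2-2d$$
is nonincreasing.

If $p_0=1$, then $p$ is unitary for all $t$. So $\dot pp^{-1}=\alpha'-p\alpha p^{-1}$ is both Hermitian and skew-Hermitian. Thus $p\equiv1$ and $T=T'$. ∎

For $T\in W$, the matrix $\mathbf z(T)$ is conjugate to $iT_2(t)-T_3(t)$ for every $t$. The skew-Hermitian part of the latter tends to $0$, so $\mathbf z(T)$ has real spectrum. By injectivity of $\mathbf z$, the set $W$ is therefore the disjoint union of the manifolds $\mathcal M$, one for each orbit in $\mathfrak g_{\mathbb C}'$. Both $\mathbf z$ and $\mathbf x$ are bijections $W\to\mathfrak g_{\mathbb C}'$.

**Lemma 3.3.** *For $T\in W$, each $|T_j(t)|$ is nonincreasing, and*
$$|T_1(t)|=|T_3(t)|\le C/t,$$
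*where $C$ depends only on $\mathfrak g$. The maps $\mathbf z,\mathbf x:W\to\mathfrak g_{\mathbb C}'$ are homeomorphisms.*

*Proof.* For each $j$,
$$\tfrac d{dt}|T_j|^2=2\langle T_1,[T_2,T_3]\rangle,\qquad\tfrac{d^2}{dt^2}|T_j|^2=2\sum_{k<l}|[T_k,T_l]|^2.$$
So the three functions $|T_j|^2$ differ by constants. The function $y=|T_1|^2=|T_3|^2$ is convex and tends to $0$. Hence all three are nonincreasing, and $\dot y\to0$.

A matrix $z$ with real spectrum satisfies $|z-z^*|^2\le C'|[z,z^*]|$. This is a case of Henrici's inequality [He]. To prove it, make $z$ upper triangular in a unitary basis and put $E=\operatorname{diag}(d,d-1,\dots,1)$. Then
$$\operatorname{tr}(E[z,z^*])=\sum_{k<l}(l-k)|z_{kl}|^2\ge\tfrac12|z-z^*|^2.$$

Applying the inequality to $iT_2(t)-T_3(t)$ gives $\ddot y\ge\delta y^2$, where $\delta>0$ depends only on $d$. Multiply by $-\dot y\ge0$ and integrate over $[t,\infty)$ to get $\dot y^2\ge\frac23\delta y^3$. So $\frac d{dt}y^{-1/2}\ge\sqrt{\delta/6}$ while $y>0$. Hence $y\le6/(\delta t^2)$.

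Suppose the initial values of a sequence in $W$ converge. The solutions are uniformly bounded, so they converge locally uniformly to a solution on $[0,\infty)$. The limit inherits the bound $C/t$, so it lies in $W$. Thus $W$ is closed in $\mathfrak u^3$.

Finally, $|T(0)|^2\le2|\mathbf z(T)|^2=2|\mathbf x(T)|^2$. So $\mathbf z$ and $\mathbf x$ are proper continuous bijections, and hence homeomorphisms. ∎

### 3.2. The potential

From now on we identify $W$ with $\mathfrak g_{\mathbb C}'$ by $\mathbf z$. Each $G_{\mathbb C}$-orbit then carries $g$ and the forms $\omega_j$, and $I_1$ is multiplication by $i$. Define
$$\rho(z)=\int_0^\infty|T_1(t)|^2\,dt.$$
By Lemma 3.3 and dominated convergence, $\rho$ is continuous. It is homogeneous and invariant under $\operatorname{Aut}\mathfrak u$.

**Lemma 3.4.**

1. *For each $\gamma\in\mathfrak g_{\mathbb C}$, the squared $g$-length $Q_z(\gamma)$ of the tangent vector $[\gamma,z]$ is continuous and homogeneous in $z\in\mathfrak g_{\mathbb C}'$.*
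2. *On each orbit, $\rho$ is smooth, $dd^c\rho=\omega_1$, and $d\rho([ia,z])=B(T_1(0),a)$ for $a\in\mathfrak u$.*

*Proof.* Fix $z$ and $a\in\mathfrak u$. Let $T^s\in W$ correspond to $e^{isa}ze^{-isa}$. It depends smoothly on $s$ by Theorem 3.1. Let $p_s(t)$ be given by Lemma 3.2 for the pair $T^0,T^s$, with $p_s(0)=e^{isa}$.

Write $\delta=\partial_s|_{s=0}$ and $\delta p=w+iu$, with $w(t),u(t)\in\mathfrak u$. Then $w(0)=0$ and $u(0)=a$. Since $p_s-(p_s^*)^{-1}=2isu+o(s)$, Lemma 3.2 gives
$$|u(t)|\le|a|. \tag{4}$$
Differentiate the identities $\dot p=\alpha'p-p\alpha$ and $\beta'=p\beta p^{-1}$ with respect to $s$. This gives $\dot w=[u,T_1]$ and
$$\delta T_1=[w,T_1]+\dot u,\qquad\delta T_2=[w,T_2]-[u,T_3],\qquad\delta T_3=[w,T_3]+[u,T_2]. \tag{5}$$
Substituting (5) into the linearization of $\dot T_1=[T_2,T_3]$ yields
$$\ddot u=-\sum_j(\operatorname{ad}T_j)^2u. \tag{6}$$

*Proof of (1).* For any solution of (6), the function $|u|^2$ is convex. A bounded convex function on a half-line is nonincreasing. So (6) has at most one bounded solution with $u(0)=a$.

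Let $z_N\to z$. By (4), (6) and Lemma 3.3, the corresponding functions $u_N$ and $\ddot u_N$ are uniformly bounded, and hence so are the $\dot u_N$. By Arzelà–Ascoli and the uniqueness just proved, $u_N\to u$ in $C^1_{\rm loc}$.

Theorem 3.1(1) and (5) give
$$Q_z(a)=\omega_1(a^\#,I_1a^\#)=B(\delta T_1(0),a)=B(\dot u(0),a).$$
This is continuous in $z$. It is homogeneous because scaling $z$ by $\lambda$ replaces $u(t)$ by $u(\lambda t)$. The general case follows from
$$Q_z(a+ib)=Q_z(a)+Q_z(b)+2B([a,T_1(0)],b)\qquad(a,b\in\mathfrak u).$$

*Proof of (2).* The quantity $|T_2|^2+|T_3|^2-2|T_1|^2=\operatorname{Re}B(z,z)$ is independent of $s$ and $t$. So (5) gives
$$\delta|T_1|^2=\tfrac14\,\delta\big(2|T_1|^2+|T_2|^2+|T_3|^2\big)=\langle T_1,\dot u\rangle+\langle[T_2,T_3],u\rangle=\tfrac d{dt}\langle T_1,u\rangle.$$
Integrate over $[0,R]$. By (4) and Lemma 3.3, the boundary term at $R$ is at most $C|a|/R$ in absolute value, uniformly in $z$. We may therefore let $R\to\infty$ under the derivative, which gives
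$$\tfrac d{ds}\big|_{s=0}\,\rho(e^{isa}ze^{-isa})=B(T_1(0),a).$$

Thus the continuous function $\rho$ has smooth derivatives along the vector fields $a^\#$ and $I_1a^\#$. These span the tangent spaces, so $\rho$ is smooth on the orbit. The forms $dd^c\rho$ and $\omega_1$ have type $(1,1)$ and have the same contraction with every $a^\#$. Hence they are equal. ∎

**Lemma 3.5.** *The restriction of $\rho$ to $\mathfrak p_{\mathbb C}'\setminus0$ is a potential for the action of $K$ on $V=\mathfrak p_{\mathbb C}$.*

*Proof.* By Lemma 3.4, everything except (L) is clear, and $g_\rho=g$ on orbits.

Write $v\in\mathfrak g_{\mathbb C}$ as $v=i(v_2+iv_3)$ with $v_2,v_3\in\mathfrak u$. For $\gamma=a-ib$ with $a,b\in\mathfrak u$, put $\ell_\gamma(v)=B(v_2,a)+B(v_3,b)$. By Theorem 3.1(1), the $g$-gradient of $\ell_\gamma$ on a $G_{\mathbb C}$-orbit is
$$I_2a^\#+I_3b^\#=I_2[\gamma,z].$$
These vectors fill the tangent space and have squared length $Q_z(\gamma)$. So for every tangent vector $v$,
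$$g(v)=\sup_\gamma\big(2\ell_\gamma(v)-Q_z(\gamma)\big).$$

For arbitrary $v\in\mathfrak g_{\mathbb C}$ define
$$q_{m,z}(v)=\sup_\gamma\Big(2\ell_\gamma(v)-Q_z(\gamma)-\tfrac1m|z|\,|\gamma|^2\Big).$$
This is the dual of a positive definite quadratic form that depends continuously on $z\ne0$. So it is a quadratic form, continuous in $z$. On tangent vectors it increases to $g(v)$ as $m\to\infty$.

By Lemma 3.4(1), $Q_z(\gamma)\le C|z||\gamma|^2$ for some constant $C$. Hence $q_{1,z}(v)\ge|v|^2/((C+1)|z|)$. Restricting the forms $q_{m,z}$ to $\mathfrak p_{\mathbb C}$ proves (L). ∎

## 4. Proofs of the main results

### Proof of Theorem A

By §3.1, $\Psi=\mathbf x\circ\mathbf z^{-1}$ is a homeomorphism of $\mathfrak g_{\mathbb C}'$. It commutes with $K\times\mathbb R_+$ and restricts to a diffeomorphism of each $G_{\mathbb C}$-orbit.

Following Vergne [V1], consider the involution $T\mapsto T^\dagger=(\theta T_1,-\theta T_2,-\theta T_3)$ of $W$. It satisfies
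$$\mathbf z(T^\dagger)=-\theta\,\mathbf z(T),\qquad\mathbf x(T^\dagger)=\overline{\mathbf x(T)}.$$
Passing to fixed points, $\Psi$ restricts to a homeomorphism $\mathfrak p_{\mathbb C}'\to\mathfrak g'$. For $z\in\mathfrak p_{\mathbb C}'$, the $\mathfrak k$-component of $\Psi(z)$ is $T_1(0)$.

*Orbits.* Let $\mathcal O\subset\mathfrak g_{\mathbb C}'$ be a $G_{\mathbb C}$-orbit. If nonempty, $\mathcal O\cap\mathfrak p_{\mathbb C}$ and $\mathcal O\cap\mathfrak g$ are fixed sets of involutions of $\mathcal O$. They are therefore submanifolds, with tangent spaces $[\mathfrak k_{\mathbb C},z]$ and $[\mathfrak g,x]$. So their components are orbits of the identity components of $K_{\mathbb C}$ and $G$. The group $K$ meets every component of both groups. Hence $\Psi$ maps $K_{\mathbb C}$-orbits diffeomorphically onto $G$-orbits.

For $x\in\mathfrak p$, the constant solution $(0,-ix,0)$ shows that $\Psi(x)=x$. For an $\mathfrak{sl}_2$-triple in $\mathfrak g$ with $\theta e=-f$, the solution
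$$T(t)=\frac1{2(1+t)}\big(e-f,\ -i(e+f),\ ih\big)$$
shows that $\Psi\big(\frac12(e+f-ih)\big)=e$. So $\Psi$ has properties 1 and 4.

*Forms.* The form $\omega_1+i\omega_2$ has type $(2,0)$ for $I_3$, and its contraction with $a^\#$ is $dB(\mathbf x,a)$. It is therefore the pullback by $\mathbf x$ of the holomorphic KKS form of $\mathcal O$. Taking real parts and using Lemma 3.4(2), we get on each $K_{\mathbb C}$-orbit
$$\Psi^*\omega_{KKS}=dd^c\rho,\qquad B(\Psi(z),a)=m_\rho^a(z)\quad(a\in\mathfrak k).$$

*Conclusion.* The representation $V=\mathfrak p_{\mathbb C}$ satisfies the hypotheses of §2. Each fibre of the quotient map has finitely many orbits, by Kostant and Rallis [KR]. If $[\mathfrak k,z]=0$, then $B([z,\mathfrak p],\mathfrak k)=0$, so $z$ is central and hence zero.

By Lemma 3.5 and Theorem 2.1, some homeomorphism $F$ of $X=\mathfrak p_{\mathbb C}'$ carries $|z|$ to $\rho$. Put $\Phi=\Psi\circ F$. Since $F$ is equivariant and preserves each orbit, $\Phi$ has properties 1, 2 and 4. Finally, for $a\in\mathfrak k$,
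$$B(\Phi(z),a)=m^a_{|z|}(z)=\frac{\operatorname{Re}B([ia,z],\bar z)}{|z|}=\frac{B(a,i[z,\bar z])}{|z|}.$$
This is property 3. ∎

### Proof of Corollary B

A nilpotent $K_{\mathbb C}$-orbit is stable under $\mathbb C^*$. So $O_\theta$ is the product of $\mathbb R_+$ with the Hopf circle bundle over $\mathbb P(O_\theta)$, and $dd^c|z|=d(r\alpha)$ is the induced symplectic form. Part 1 now follows from Theorem A.

The map $z\mapsto|z|z$ is a $K$-equivariant homeomorphism of $\mathcal N_\theta$ that restricts to a diffeomorphism of each orbit. It pulls $d^c|z|$ back to $\frac12d^c|z|^2$, and $i[z,\bar z]/|z|$ back to $i[z,\bar z]$. This proves part 2. ∎

### Proof of Corollary C

Part 1 follows from Theorem A, since $\mathfrak p_{\mathbb C}'$ and $\mathfrak g'$ are closed.

For part 2 we pass through real nearby cycles, as in [CN]. Fix a regular element $x\in\mathfrak a=\operatorname{Lie}A\subset\mathfrak p$. Grinberg's sheaf is the sheaf of nearby cycles of the constant sheaf for the family $K_{\mathbb C}\cdot tx$ as $t\to0$. Computed along the positive real ray, it is $(Rj_*\mathbb C)|_{\mathcal N_\theta}$, where
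$$j:\bigcup_{t>0}K_{\mathbb C}\cdot tx\hookrightarrow\mathfrak p_{\mathbb C}'.$$
By Theorem A(4), $\Phi$ carries this sheaf to $(Rj'_*\mathbb C)|_{\mathcal N_{\mathbb R}}$, where $j':\bigcup_{t>0}G\cdot tx\hookrightarrow\mathfrak g'$.

Consider the proper map
$$\tilde\pi:G\times_P(\mathbb R_{\ge0}\,x+\mathfrak n)\to\mathfrak g'.$$
For $t>0$ we have $tx+\mathfrak n=P\cdot tx$, and the stabilizer of $tx$ is $MA\subset P$. So $\tilde\pi$ maps the part $t>0$ homeomorphically onto $\bigcup_{t>0}G\cdot tx$. The source of $\tilde\pi$ is a manifold with boundary, and that part is its interior. Hence $Rj'_*\mathbb C=R\tilde\pi_*\mathbb C$. Over $\mathcal N_{\mathbb R}$ the map $\tilde\pi$ is $\pi$, so proper base change gives $(Rj'_*\mathbb C)|_{\mathcal N_{\mathbb R}}=R\pi_*\mathbb C$. ∎
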